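\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\law}{\overset{\rm law}{=}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\ii}{\mathrm i}

\title[An Exactly Solvable Log-Correlated Field]{On an Exactly Solvable Log-Correlated Field, Barnes Beta Distributions and the Derivative Martingale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60G70, 60G57; Secondary 33B15, 33C70, 60E07}

\begin{document}

\begin{abstract}
A stationary log-correlated field on $n+1$ lattice sites is constructed whose maximum has an explicit law for every $n$. The field is a lattice version of the Bacry--Muzy cone construction with beta and gamma weights, and it exists throughout the subcritical and critical range. The Laplace transform of the maximum is shown to be a finite product of ratios of gamma functions, and the exponential of the maximum is factorized into independent Barnes beta, beta and gamma variables. The extremal process is shown to converge, with explicit centering, to a Cox process directed by Gaussian multiplicative chaos, and at criticality by the derivative martingale. The Selberg integral distribution is thereby obtained, factor by factor, as the limit of an identity that holds at finite size.
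\end{abstract}

\maketitle

\section{Introduction}

The law of the total mass of the limit lognormal measure, or Gaussian multiplicative chaos, on the unit interval was conjectured by Ostrovsky \cite{O09,O13a} and by Fyodorov, Le Doussal and Rosso \cite{FLDR}. The circle was treated earlier by Fyodorov and Bouchaud \cite{FB}. Our starting point is \cite{O14}. There the Mellin transform of this law is written as an infinite product of ratios of gamma functions, the law is split into a lognormal, a Fr\'echet and three Barnes beta factors, and its critical limit is proposed as the law of the derivative martingale. Much of the interest in these distributions comes from their role in the limit laws of maxima of log-correlated fields.

The continuum conjectures are now theorems. Remy \cite{R} and Remy and Zhu \cite{RZ} proved them by methods of conformal field theory, and the critical case follows by passing to the limit, see \cite{APS,Pow}. Limit laws of maxima are known for Gaussian fields \cite{DRZ} and for the circular $\beta$-ensemble \cite{PZ,LNPZ}. These results on maxima are asymptotic, and their centering involves a constant that is not explicit. The theory of random growth, by contrast, has models that can be solved at every finite size, such as last passage percolation with geometric weights \cite{J} and the log-gamma polymer \cite{S}. We know of no earlier stationary log-correlated lattice field whose maximum has a closed-form law at every size. The closest finite-size identity concerns a total mass: in the work of Chhaibi and Najnudel \cite{CN}, the mass of the $n$th Bernstein--Szeg\H{o} approximation of chaos on the circle is a product of $n$ independent inverse beta variables.

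This paper constructs such a field and proves three things about it. First, we compute the law of its maximum. We attach an independent random variable to every proper subinterval of $\{0,\dots,n\}$ and let $V_n(x)$ be the sum over the intervals that contain $x$. The field depends on a parameter $\tau\ge1$, and its covariance is $\frac2\tau\log\frac{n+1}{|x-y|+1}+O(1)$. In the critical case $\tau=1$, an inner interval with $k$ sites contributes $E/(k-1)+E'/(k+1)$, where $E,E'$ are standard exponentials and the first term is omitted if $k=1$. We show that for every $n$,
\begin{equation}\label{ratio}
\frac{\E\bigl[e^{q\max_xV_n(x)}\bigr]}{\E\bigl[e^{qV_n(0)}\bigr]}
=\prod_{j=1}^n\frac{\Gamma(1+j\tau-q)\,\Gamma(2+\tau+j\tau-q)}{\Gamma(1+j\tau)\,\Gamma(2+\tau+j\tau-2q)},\qquad \Re(q)<1,
\end{equation}
where the denominator on the left is itself a product of gamma functions. For example, at $\tau=1$ the expected maximum of the centered field on $N$ sites is exactly $H_N+H_{N+1}-5/2$, where $H_N$ is the harmonic number. Our main result, Theorem \ref{main}, has two further boundary parameters, which correspond to the two endpoint exponents of the Selberg integral.

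Second, we factorize the exponential of the maximum. Each of the five factors of the Selberg integral distribution in \cite{O14} has an exact counterpart at finite $n$. The three factors of type $\beta_{2,2}$ become factors of type $\beta_{2,3}$, and the lognormal factor becomes a product of $n$ powers of gamma variables. In particular, the maximum is infinitely divisible for every $n$.

Third, we prove that the extremal process converges to a Cox process directed by the limit lognormal measure if $\tau>1$ and by the derivative martingale if $\tau=1$. All constants are explicit. As a by-product we obtain new proofs of the known laws of both total masses. These proofs use no conformal field theory, and they treat the critical case directly.

The field is Gaussian only in the limit of large scales. The variables attached to the shortest intervals have exponential tails, and they play the role of thermal noise. For this reason the maximum exceeds the mean of the field by $(1+1/\tau)\log n+O(1)$, and the term $-\frac32\log\log n$ of Gaussian lattice fields is absent even at $\tau=1$. We make no claim about the finite-size law of the maximum of a Gaussian field.

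Several ingredients are borrowed. The geometry is that of Bacry and Muzy \cite{BM}. The special-function input is a Mellin--Barnes integral of Gustafson \cite{G90,G94}, which we continue to negative values of its coupling. The passage between nested and coinciding contours is familiar from Macdonald processes \cite{BC}. There is also a combinatorial precedent: Zeilberger \cite{Z} computed the volume of the Chan--Robbins--Yuen polytope, which is cut out by constraints of the same form as the event $\{\max V_n\le h\}$, from the Morris identity with a negative exponent. The barrier argument at criticality is of a standard type, see \cite{DRSV}.

The paper is organized as follows. Sections 2 and 3 review Barnes beta distributions, the limit lognormal measure and Gustafson's integrals, and state our nested contour integral. Section 4 defines the field and computes the law of its maximum. Section 5 gives the factorization and Section 6 the scaling limit. Section 7 contains two deferred proofs, and Section 8 gives our conclusions.

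\section{A Review of Barnes Beta Distributions and the Limit Lognormal Measure}

We write $G_a$ for a gamma variable of shape $a$ and unit scale, $E=G_1$, and $B_{a,b}$ for a beta variable, with $B_{a,0}=1$. Factors in an identity in law are always independent. Throughout, $\tau\ge1$, $\alpha_1,\alpha_2>0$ and $\alpha=\alpha_1+\alpha_2$. The Selberg exponents $\lambda_i$ of \cite{O14} are given by $\alpha_i=1+\tau(1+\lambda_i)$.

For $b_0>0$ and $b_1,b_2\ge0$ let
\[
\eta(s)=\frac{\Gamma(s+b_0)\,\Gamma(s+b_0+b_1+b_2)}{\Gamma(s+b_0+b_1)\,\Gamma(s+b_0+b_2)}.
\]

\begin{theorem}[Ostrovsky \cite{O13b,O14}]\label{barnes}
For $1\le n\le\infty$ there is a random variable $\beta_n(b_0,b_1,b_2)$ in $(0,1]$ with infinitely divisible logarithm such that
\[
\E\bigl[\beta_n(b_0,b_1,b_2)^s\bigr]=\prod_{j=0}^{n-1}\frac{\eta(s+j\tau)}{\eta(j\tau)},\qquad\Re(s)>-b_0.
\]
\end{theorem}

For $n=\infty$ this is the Barnes beta distribution $\beta_{2,2}$ with periods $(1,\tau)$. For finite $n$ it is $\beta_{2,3}$ with the extra parameter $b_3=n\tau$. If $b_1b_2=0$ it is the constant $1$. Clearly $\beta_n\to\beta_\infty$ in law. Set
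\begin{align*}
X_{1,n}&=\beta_n^{-1}\bigl(\min(\alpha_1,\alpha_2),\ \tfrac12|\alpha_1-\alpha_2|,\ \tfrac12|\alpha_1-\alpha_2|\bigr),\\
X_{2,n}&=\beta_n^{-1}\bigl(\tfrac\alpha2,\ \tfrac12,\ \tfrac\tau2\bigr),\\
X_{3,n}&=\beta_n^{-1}\bigl(\min(\alpha,1+\tau),\ \tfrac12|\alpha-1-\tau|,\ \tfrac12|\alpha-1-\tau|\bigr).
\end{align*}
Let $L=\exp\mathcal N(0,4\log2/\tau)$, let $Y\law E^{-1/\tau}$, and define
\begin{equation}\label{Mbar}
\overline M=2\pi\,2^{(1+\tau-2\alpha)/\tau}\,L\,X_{1,\infty}X_{2,\infty}X_{3,\infty}\,Y.
\end{equation}
For $\tau>1$ and $\lambda_i>-1/\tau$, the variable $\overline M/\Gamma(1-1/\tau)$ is the Selberg integral distribution $M_{(\tau,\lambda_1,\lambda_2)}$ of \cite[Section 5]{O14}. For $\tau=1$ and $\lambda_i=0$, the variable $\overline M$ is the critical distribution $M_c$ of \cite[Section 6]{O14}.

Next, let $\omega_\varepsilon$ be the centered Gaussian process on $[0,1]$ given by the cone construction of \cite{BM}. Its covariance is
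\begin{equation}\label{cov}
\E[\omega_\varepsilon(t)\omega_\varepsilon(t')]=\frac2\tau\Bigl[\log\frac1{\max(\varepsilon,|t-t'|)}+\Bigl(1-\frac{|t-t'|}\varepsilon\Bigr)_+\Bigr].
\end{equation}
Denote its variance by $\sigma_\varepsilon^2$ and put
\[
\M_\varepsilon(dt)=e^{\omega_\varepsilon(t)-\sigma_\varepsilon^2/2}\,dt\times
\begin{cases}\Gamma(1-1/\tau),&\tau>1,\\ \sigma_\varepsilon^2-\omega_\varepsilon(t),&\tau=1.\end{cases}
\]

\begin{theorem}[Existence of chaos]\label{exist}
As $\varepsilon\to0$, $\M_\varepsilon$ converges weakly, almost surely, to a finite positive measure $\M$ without atoms.
\end{theorem}

For $\tau>1$ this is due to Kahane \cite{K}. For $\tau=1$ it is due to Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV}; see \cite[Section 1.1]{BKNSW} for the covariance \eqref{cov}. In that case $\M$ is the derivative martingale, and it equals $\sqrt2\,\mu_{\sqrt2}$ in the notation of \cite{BKNSW}.

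\section{A Review of Multiple Mellin--Barnes Integrals}

All contours are vertical lines oriented upwards, and $[dz]=\prod_jdz_j/(2\pi\ii)$. We need one integral from \cite{G94}, which is also recorded as equation (1) of \cite{DM}.

\begin{theorem}[Gustafson]\label{gus}
If $a_1,\dots,a_{n+1}$ and $c_1,\dots,c_{n+1}$ have positive real parts, then
\[
\frac1{n!}\int_{(\ii\mathbb R)^n}\frac{\prod_{j=1}^n\prod_{k=1}^{n+1}\Gamma(a_k+z_j)\Gamma(c_k-z_j)}{\prod_{i\ne j}\Gamma(z_i-z_j)}\,[dz]
=\frac{\prod_{k,l=1}^{n+1}\Gamma(a_k+c_l)}{\Gamma\bigl(\sum_k(a_k+c_k)\bigr)}.
\]
\end{theorem}

For real $a,b,c,d$ let $\Sigma=a+b+c+d$ and
\begin{align*}
W(z)&=\Gamma(a+z)\Gamma(b+z)\Gamma(c-z)\Gamma(d-z),\\
\Delta(t)&=\Gamma(a+c+t)\Gamma(a+d+t)\Gamma(b+c+t)\Gamma(b+d+t).
\end{align*}
The next formula is the known normalization of the multivariable continuous Hahn weight, see \cite{G90,vD}. We recall its derivation by Gustafson's method.

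\begin{corollary}[Gustafson]\label{hahn}
For $a,b,c,d,\theta>0$,
\[
I_n:=\frac1{n!}\int_{(\ii\mathbb R)^n}\prod_{i\neq j}\frac{\Gamma(\theta+z_i-z_j)}{\Gamma(z_i-z_j)}\prod_{j=1}^nW(z_j)\,[dz]
=\prod_{j=0}^{n-1}\frac{\Gamma((j+1)\theta)}{\Gamma(\theta)}\,\frac{\Delta(j\theta)}{\Gamma(\Sigma+(n+j-1)\theta)}.
\]
\end{corollary}

\begin{proof}
Integrate
\[
\frac{\prod_{j,k}\Gamma(\frac\theta2+z_j-y_k)\Gamma(\frac\theta2-z_j+y_k)\,\prod_jW(z_j)}{n!\,(n-1)!\,\prod_{i\ne j}\Gamma(z_i-z_j)\prod_{k\ne l}\Gamma(y_k-y_l)}
\]
over $z\in(\ii\mathbb R)^n$ and $y\in(\ii\mathbb R)^{n-1}$. Apart from $\prod W(z_j)$, which decays exponentially, the integrand is nonnegative, and by Theorem \ref{gus} its integral over $y$ grows at most polynomially in $z$. Hence Fubini's theorem applies. Using Theorem \ref{gus} once for the $y$ integral and once for the $z$ integral, we get
\[
\frac{\Gamma(\theta)^n}{\Gamma(n\theta)}\,I_n=\frac{\Gamma(\theta)^{n-1}\Delta(0)}{\Gamma(\Sigma+(n-1)\theta)}\,I'_{n-1},
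\]
where the prime means that $a,b,c,d$ are each increased by $\theta/2$. The formula follows by induction from $I_0=1$.
\end{proof}

We need the case $\theta=-\tau$, for which both the kernel and the contours must be changed. Define
\begin{equation}\label{K}
K(z)=z\,\frac{\Gamma(z-\tau)}{\Gamma(z+\tau+1)}.
\end{equation}

\begin{theorem}[Nested contour integral]\label{nested}
Suppose that $-\min(a,b)<r_1<\dots<r_n<\min(c,d)$ and $r_{j+1}-r_j>\tau$ for all $j$. Then
\begin{equation}\label{nest}
\int_{\Re z_j=r_j}\prod_{i<j}K(z_j-z_i)\prod_{j=1}^nW(z_j)\,[dz]
=\prod_{j=0}^{n-1}\frac{\Gamma(1+\tau)}{\Gamma(1+(j+1)\tau)}\,\frac{\Delta(-j\tau)}{\Gamma(\Sigma-(n+j-1)\tau)}.
\end{equation}
\end{theorem}

The proof is given in Section 7.

\section{The Lattice Field and the Law of Its Maximum}

Let
\[
f(u)=(1+u)(1-u)_+^{2\tau-1},\qquad u\ge0.
\]
On $(0,1)$ we have $-f'(u)=2(\tau-1+\tau u)(1-u)^{2\tau-2}$. Thus $f$ is a survival function exactly when $\tau\ge1$, which is the range of Theorem \ref{exist}. Define random variables $U_k$ and $\Theta_k(\gamma)$, for $\gamma>0$, by
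\begin{align*}
\Pb[U_1>u]&=f(u),& U_k&\law B_{\tau(k-1),\tau}\,B_{\tau k+1,\tau}\quad(k\ge2),\\
\Theta_1(\gamma)&\law G_1G_\gamma,& \Theta_k(\gamma)&\law G_{\tau(k-1)}\,G_{\tau(k-1)+\gamma}\quad(k\ge2).
\end{align*}
By an \emph{interval} we mean a nonempty set of consecutive integers that is a proper subset of $\{0,\dots,n\}$. Its length $|I|$ is its cardinality. An interval is \emph{left} if it contains $0$, \emph{right} if it contains $n$, and \emph{inner} otherwise.

\begin{definition}\label{def}
Attach independent weights $U_I$ to the intervals. If $|I|=k$, the law of $U_I$ is that of $U_k$, $\Theta_k(\alpha_1)$ or $\Theta_k(\alpha_2)$ according as $I$ is inner, left or right. Set
\[
V_n(x)=-\sum_{I\ni x}\log U_I\quad(0\le x\le n),\qquad Z_n=\exp\Bigl(\max_{0\le x\le n}V_n(x)\Bigr).
\]
The field is \emph{homogeneous} if $\alpha_1=\alpha_2=1+\tau$, that is, if $\lambda_1=\lambda_2=0$. We write $\Theta_k=\Theta_k(1+\tau)$.
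\end{definition}

The homogeneous field has an exact lattice form of the stochastic scale invariance of \cite{BM}.

\begin{theorem}[Stationarity and scale invariance]\label{scale}
Let the field be homogeneous and let $J=\{y,\dots,y+d\}$ be an interval. With $V_0=0$,
\[
\bigl(V_n(y+x)\bigr)_{0\le x\le d}\law\Bigl(V_d(x)-\sum_{k=d+1}^n\log\Theta_k\Bigr)_{0\le x\le d}.
\]
The sum is independent of $V_d$ and is the contribution of the intervals that contain $J$. In particular, $V_n$ is stationary and
\[
{\rm Cov}\bigl(V_n(x),V_n(y)\bigr)=\sum_{k=|x-y|+1}^n{\rm Var}(\log\Theta_k)=\frac2\tau\log\frac{n+1}{|x-y|+1}+O\Bigl(\frac1{|x-y|+1}\Bigr).
\]
\end{theorem}

\begin{proof}
We have
\begin{equation}\label{bg}
\Theta_k\law U_k\,\Theta_{k+1},\qquad k\ge1.
\end{equation}
For $k\ge2$ this is the identity $G_a\law B_{a,b}G_{a+b}$ used twice. For $k=1$ it follows by comparing Mellin transforms, since $\E[U_1^s]$ is proportional to $(\tau+s)\Gamma(1+s)/\Gamma(2\tau+1+s)$, see \eqref{hats} below.

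Take $J=\{0,\dots,n-1\}$ and group the intervals by their intersection with $J$. For $1\le l\le n-1$, the set $\{l,\dots,n-1\}$ arises from one inner interval of length $k=n-l$ and one right interval of length $k+1$. By \eqref{bg} its total weight has the law of $\Theta_k$. The weight of $J$ has the law of $\Theta_n$, and the other weights are unchanged. This proves the claim for this $J$. The general case follows by symmetry and iteration. Finally, ${\rm Var}(\log G_a)=\psi'(a)=1/a+O(a^{-2})$, where $\psi$ is the digamma function.
\end{proof}

We can now state and prove the main result.

\begin{theorem}[Law of the maximum]\label{main}
For all $n\ge1$, $\tau\ge1$, $\alpha_1,\alpha_2>0$ and $\Re(q)<\min(1,\alpha_1,\alpha_2)$,
\begin{equation}\label{maineq}
\E[Z_n^q]=\Gamma(1-q)\prod_{j=1}^{n-1}\frac{\Gamma(j\tau-q)}{\Gamma(j\tau)}
\prod_{j=0}^{n-1}\frac{\Gamma(\alpha_1+j\tau-q)}{\Gamma(\alpha_1+j\tau)}\,\frac{\Gamma(\alpha_2+j\tau-q)}{\Gamma(\alpha_2+j\tau)}\,\frac{\Gamma(\alpha+j\tau-q)}{\Gamma(\alpha+j\tau-2q)}.
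\end{equation}
\end{theorem}

\begin{proof}
For real $q$ in the stated range every $\E[U_I^{-q}]$ is finite, and $Z_n^q\le\sum_xe^{qV_n(x)}$. Hence both sides are holomorphic in the half-plane, and it suffices to take $q=-s$ with $s>0$. The sign $\propto$ denotes equality up to a positive factor that does not depend on $s$.

Let $g_i(u)=\Pb[\Theta_1(\alpha_i)>u]$, and let $f_I$ be $f$, $g_1$ or $g_2$ according as $I$ is inner, left or right. With the notation $\hat f(z)=\int_0^\infty u^{z-1}f(u)\,du$, Euler's integrals give, for $\Re(z)>0$,
\begin{equation}\label{hats}
\hat f(z)=\frac{2(\tau+z)\,\Gamma(2\tau)\,\Gamma(z)}{\Gamma(z+2\tau+1)}=2\Gamma(2\tau)K(\tau+z),\qquad
\hat g_i(z)=\frac{\Gamma(z)\Gamma(z+\alpha_i)}{\Gamma(\alpha_i)}.
\end{equation}
These functions are integrable on vertical lines, since $\hat f(z)=O(|z|^{-2\tau})$ there. Comparing \eqref{hats} with the moments of beta and gamma variables, we see that all three types of weights obey the same rule:
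\begin{equation}\label{rule}
\Pb[U_I>u]=f_I(u)\ \text{ if }|I|=1,\qquad
\E[U_I^z]=\frac{\hat f_I(\tau(|I|-1)+z)}{\hat f_I(\tau(|I|-1))}\ \text{ if }|I|\ge2.
\end{equation}

Let $P_x=\prod_{I\ni x,\,|I|\ge2}U_I$. Conditioning on the weights of length at least $2$, we obtain
\[
\frac1s\,\E[Z_n^{-s}]=\int_0^\infty t^{s-1}\,\Pb[Z_n^{-1}>t]\,dt=\E\int_0^\infty t^{s-1}\prod_{x=0}^nf_{\{x\}}(t/P_x)\,dt.
\]
For $x<n$ substitute the inversion formula
\[
f_{\{x\}}(t/P_x)=\int\hat f_{\{x\}}(s_x)\,(P_x/t)^{s_x}\,\frac{ds_x}{2\pi\ii},\qquad\Re(s_x)=\frac s{n+1}.
\]
The integral over $t$ then equals $\hat f_{\{n\}}(s_n)P_n^{s_n}$, where $s_n=s-s_0-\dots-s_{n-1}$ also has real part $s/(n+1)$. All integrals converge absolutely, because the weights have finite positive moments. Write $s_I=\sum_{x\in I}s_x$, so that $\prod_xP_x^{s_x}=\prod_{|I|\ge2}U_I^{s_I}$. By \eqref{rule}, the single sites and the longer intervals now enter in the same way:
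\begin{equation}\label{allint}
\frac1s\,\E[Z_n^{-s}]\propto\int\prod_I\hat f_I\bigl(\tau(|I|-1)+s_I\bigr)\prod_{x<n}\frac{ds_x}{2\pi\ii}.
\end{equation}

Change variables to $z_j=\tau(j-1)+s_0+\dots+s_{j-1}$, $1\le j\le n$, and put $c=\tau(n-1)+s$. By \eqref{hats}, the factors in \eqref{allint} are, up to constants,
\begin{align*}
&\Gamma(z_j)\,\Gamma(z_j+\alpha_1)&&\text{for the left interval }\{0,\dots,j-1\},\\
&\Gamma(c-z_j)\,\Gamma(c+\alpha_2-z_j)&&\text{for the right interval }\{j,\dots,n\},\\
&K(z_j-z_i)&&\text{for the inner interval }\{i,\dots,j-1\}.
\end{align*}
The abscissas $r_j=\tau(j-1)+js/(n+1)$ lie in $(0,c)$, and their gaps exceed $\tau$. So \eqref{allint} is the integral of Theorem \ref{nested} with $a=0$, $b=\alpha_1$ and $d=c+\alpha_2$. Replacing $j$ by $n-1-j$ in \eqref{nest}, we get
\begin{equation}\label{prop}
\E[Z_n^{-s}]\propto s\prod_{j=0}^{n-1}\frac{\Gamma(s+j\tau)\Gamma(s+\alpha_1+j\tau)\Gamma(s+\alpha_2+j\tau)\Gamma(s+\alpha+j\tau)}{\Gamma(2s+\alpha+j\tau)}.
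\end{equation}
The constant is fixed by letting $s\downarrow0$.
\end{proof}

\begin{corollary}[Homogeneous field]\label{homog}
The homogeneous field satisfies \eqref{ratio}, and
\[
\E\bigl[\max_xV_n(x)\bigr]-\E[V_n(0)]=\sum_{j=1}^n\bigl[\psi(2+\tau+j\tau)-\psi(1+j\tau)\bigr].
\]
For $\tau=1$ the right-hand side equals $H_{n+1}+H_{n+2}-5/2$.
\end{corollary}

\begin{proof}
By Theorem \ref{scale}, $e^{-V_n(0)}\law\Theta_1\cdots\Theta_n$. Divide \eqref{maineq} by $\prod_k\E[\Theta_k^{-q}]$ to get \eqref{ratio}, and differentiate at $q=0$.
\end{proof}

\begin{remark}
At $q=1$ the product in \eqref{ratio} telescopes to $n+1$. This is the expected value, since the far tail of the maximum should be the sum of the tails at the $n+1$ sites.
\end{remark}

\section{Factorization and the Selberg Integral Distribution}

Formula \eqref{maineq} is a finite counterpart of the infinite product in \cite[Section 5]{O14}. In this section we show that the decomposition \eqref{Mbar} has a finite counterpart too.

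\begin{theorem}[Factorization]\label{factor}
For every $n\ge1$,
\begin{equation}\label{fact}
Z_n\law16^n\,X_{1,n}\,X_{2,n}\,X_{3,n}\;B_{1,n}^{-1/\tau}\;B_{1,n\tau-1}^{-1}\prod_{j=n}^{2n-1}G_{\alpha+j\tau}^{-2}.
\end{equation}
In particular, $\max_xV_n(x)$ is infinitely divisible.
\end{theorem}

\begin{proof}
Let $\Pi(y)=\prod_{j=0}^{n-1}\Gamma(s+y+j\tau)$. Applying the duplication formula and separating even and odd $j$, we find
\[
\prod_{j=0}^{2n-1}\Gamma(2s+\alpha+j\tau)\propto16^{ns}\,\Pi\bigl(\tfrac\alpha2\bigr)\Pi\bigl(\tfrac{\alpha+1}2\bigr)\Pi\bigl(\tfrac{\alpha+\tau}2\bigr)\Pi\bigl(\tfrac{\alpha+1+\tau}2\bigr).
\]
Hence \eqref{prop} is proportional to
\[
16^{-ns}\cdot\frac{\Pi(\alpha_1)\Pi(\alpha_2)}{\Pi(\frac\alpha2)^2}\cdot
\frac{\Pi(\frac\alpha2)\Pi(\frac{\alpha+1+\tau}2)}{\Pi(\frac{\alpha+1}2)\Pi(\frac{\alpha+\tau}2)}\cdot
\frac{\Pi(1+\tau)\Pi(\alpha)}{\Pi(\frac{\alpha+1+\tau}2)^2}\cdot
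\frac{s\,\Pi(0)}{\Pi(1+\tau)}\cdot\prod_{j=n}^{2n-1}\Gamma(2s+\alpha+j\tau).
\]
By Theorem \ref{barnes}, the first three fractions are proportional to $\E[X_{i,n}^{-s}]$, $i=1,2,3$. The fourth is
\[
\frac{\Gamma(1+s)}{\Gamma(n\tau+s)}\prod_{j=1}^n\frac1{s+j\tau}\propto\E\bigl[B_{1,n\tau-1}^s\bigr]\,\E\bigl[B_{1,n}^{s/\tau}\bigr].
\]
The last product is proportional to $\prod_j\E[G_{\alpha+j\tau}^{2s}]$. This proves \eqref{fact}. The logarithm of each factor is infinitely divisible.
\end{proof}

Define the normalizing sequence
\begin{equation}\label{nu}
\nu_n=\frac{\tau\,n^{2+1/\tau}}{(\tau^n\,n!)^2}.
\end{equation}

\begin{corollary}[Limit law]\label{limit}
As $n\to\infty$, $Z_n/\nu_n$ converges in law to $\overline M/E$.
\end{corollary}

\begin{proof}
In law, $X_{i,n}\to X_{i,\infty}$, $(nB_{1,n})^{-1/\tau}\to Y$ and $n\tau B_{1,n\tau-1}\to E$. The variable $\log(G_a/a)$ has mean $-1/(2a)+O(a^{-2})$, variance $1/a+O(a^{-2})$ and fourth moment $O(a^{-2})$. Since $\sum_{j=n}^{2n-1}(\alpha+j\tau)^{-1}\to(\log2)/\tau$, the central limit theorem gives
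\[
\prod_{j=n}^{2n-1}\Bigl(\frac{G_{\alpha+j\tau}}{\alpha+j\tau}\Bigr)^{-2}\to2^{1/\tau}L .
\]
By Stirling's formula, $\prod_{j=n}^{2n-1}(\alpha+j\tau)^2\sim16^n(\tau^nn!)^2\,2^{2\alpha/\tau}/(4\pi n)$. Inserting these limits in \eqref{fact} and comparing with \eqref{Mbar} gives the result.
\end{proof}

\begin{remark}
It is shown in \cite[Section 5]{O14} that the reduced Selberg integral distribution fails to be invariant under $\tau\to1/\tau$ by the factor $\Gamma(1-q)/\Gamma(1-q/\tau)$ in its Mellin transform. Division by $E$ removes this defect. Up to scale, the maximum thus converges to the self-dual combination identified in \cite{FLDR}.
\end{remark}

\section{The Extremal Process and the Derivative Martingale}

In this section the field is homogeneous. We show that the limit in Corollary \ref{limit} is produced by the chaos measure of the field.

\begin{theorem}[Extremal process]\label{extremal}
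For every $\tau\ge1$, the point processes
\[
\sum_{x=0}^n\delta_{(x/n,\;V_n(x)-\log\nu_n)}
\]
converge in law, in the vague topology on $[0,1]\times(-\infty,\infty]$, to the Poisson process with random intensity $\M(dt)\,e^{-h}dh$.
\end{theorem}

\begin{corollary}[Law of the total mass]\label{mass}
For every $\tau\ge1$, $\M([0,1])\law\overline M$ with $\lambda_1=\lambda_2=0$. In particular, the total mass of the derivative martingale has the law of $M_c$.
\end{corollary}

\begin{proof}
The probability $\Pb[Z_n\le\nu_n/u]$ tends to $\E[e^{-u\M([0,1])}]$ by Theorem \ref{extremal}, and to $\E[e^{-u\overline M}]$ by Corollary \ref{limit}.
\end{proof}

As noted in the Introduction, the statement of Corollary \ref{mass} is known from \cite{RZ,APS,Pow}. None of those results is used here.

To prove Theorem \ref{extremal} we treat long and short intervals separately. Fix $0<\delta<1/2$ and let $\Lambda=\{x\in\mathbb Z:\delta n\le x\le(1-\delta)n\}$. For $k\ge4$ put $\F_k=\sigma(U_I:|I|\ge k)$ and
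\[
w_k(x)=\prod_{I\ni x,\ |I|\ge k}\frac{U_I^{-1}}{\E[U_I^{-1}]},\qquad S_k(x)=\log w_k(x)-\E[w_k(x)\log w_k(x)].
\]
Let $\mu_k(x)=\Gamma(1-1/\tau)\,w_k(x)$ if $\tau>1$, and $\mu_k(x)=-S_k(x)\,w_k(x)$ if $\tau=1$. For a continuous function $\phi$ supported in $[\delta,1-\delta]$ let
\[
D_k=\frac1n\sum_{x\in\Lambda}\phi(x/n)\,\mu_k(x).
\]

\begin{theorem}[Convergence of the lattice chaos]\label{chaos}
As $n\to\infty$, $D_4\to\int\phi\,d\M$ in law and $\max_{x\in\Lambda}w_4(x)/n\to0$ in probability. If $\tau=1$, then also $S_4(x)=\log(w_4(x)/n)+O(1)$ uniformly on $\Lambda$.
\end{theorem}

The proof is given in Section 7. For the short intervals, let $x\in\Lambda$ with $n$ large and write
\[
Q_x=\prod_{I\ni x,\ |I|\le3}U_I,\qquad\rho(y)=\Pb[Q_x<y],\qquad e^{V_n(x)}=e_n\,w_4(x)/Q_x,
\]
where $e_n=\prod_{I\ni x,\,|I|\ge4}\E[U_I^{-1}]$.

\begin{lemma}[Short intervals]\label{short}
The number $e_n$ does not depend on $x$, and there is $c_*>0$ such that, as $y\downarrow0$ and $n\to\infty$,
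\begin{align*}
\rho(y)&\sim c_*y,& c_*e_n/\nu_n&\sim\Gamma(1-1/\tau)/n&&(\tau>1),\\
\rho(y)&\sim c_*y\log(1/y),& c_*e_n/\nu_n&\sim1/n&&(\tau=1).
\end{align*}
Moreover, $\Pb[Q_x<y,\,Q_{x'}<y]=o(\rho(y))$ uniformly in $x\ne x'$.
\end{lemma}

\begin{proof}
The variable $Q_x$ is the product of one copy of $U_1$, two of $U_2$ and three of $U_3$. If $\tau>1$, then $\Pb[U_1<u]\sim2(\tau-1)u$, and the inverses of the other factors are integrable. If $\tau=1$, then $U_2$ has density $\frac32(1-u^2)$, so the product of two copies is less than $u$ with probability $\sim\frac94u\log(1/u)$. In this case the inverses of the other factors have moments of all orders below $2$. The asymptotics of $\rho$ follow by dominated convergence.

Consequently $\E[Q_x^{-q}]\sim c_*(1-q)^{-1}$ as $q\uparrow1$ if $\tau>1$, and $\E[Q_x^{-q}]\sim c_*(1-q)^{-2}$ if $\tau=1$. By Theorem \ref{scale},
\[
\prod_{k=1}^n\E[\Theta_k^{-q}]=\E[Q_x^{-q}]\;e_n^q\;\E[w_4(x)^q].
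\]
Letting $q\uparrow1$ and using $\E[G_a^{-1}]=1/(a-1)$, we get
\[
c_*e_n=\prod_{k=1}^n\frac1{\tau k}\prod_{k=1}^{n-1}\frac1{\tau k-1}\quad(\tau>1),\qquad c_*e_n=\frac1{n!\,(n-2)!}\quad(\tau=1).
\]
The asymptotics of $e_n/\nu_n$ now follow from \eqref{nu}.

The joint event implies $(Q_xQ_{x'})^{1/2}<y$. In this product the single-site weights have exponent $1/2$, and at most one weight of length $2$ has exponent $1$. If $\tau>1$, the inverse of the product has a finite moment of some order greater than $1$, so the probability is $o(y)$. If $\tau=1$, the exceptional weight, when present, has a bounded density, and the inverse of the remaining product is integrable. So the probability is $O(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
We first prove convergence on $(0,1)\times(-\infty,\infty]$. Let $F(t,h)=\int_{-\infty}^h\chi(t,u)\,du$, where $\chi$ is continuous with compact support in $[\delta,1-\delta]\times\mathbb R$ and $0\le F\le1$. Put
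\[
\phi(t)=\int F(t,h)e^{-h}\,dh=\int\chi(t,u)e^{-u}\,du.
\]
As $\delta$ varies, such $F$ approximate the test functions in the Laplace functional. It therefore suffices to show that
\begin{equation}\label{goal}
\E\prod_x\bigl(1-F(x/n,\,V_n(x)-\log\nu_n)\bigr)\to\E\exp\Bigl(-\int\phi\,d\M\Bigr).
\end{equation}
Take independent uniform variables $\zeta_x$ on $[0,1]$, and let $\mathcal E_x$ be the event $\zeta_x<F(x/n,V_n(x)-\log\nu_n)$. The left-hand side of \eqref{goal} is the probability that no $\mathcal E_x$ occurs.

Let $y_x=e_nw_4(x)/\nu_n$, so that $V_n(x)-\log\nu_n>u$ if and only if $Q_x<e^{-u}y_x$. By Theorem \ref{chaos} and Lemma \ref{short}, $\max_\Lambda y_x\to0$ in probability and $\rho(y_x)=(1+o(1))\mu_4(x)/n$. Here and below, $o(1)$ tends to $0$ in probability, uniformly in $x\in\Lambda$. The same statements with $\delta/2$ in place of $\delta$ show that $\sum_\Lambda\rho(y_x)$ is tight. Next,
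\[
\pi_x:=\Pb[\mathcal E_x\mid\F_4]=\int\chi(x/n,u)\,\rho(e^{-u}y_x)\,du=\bigl(\phi(x/n)+o(1)\bigr)\rho(y_x).
\]
Hence $\sum_x\pi_x=D_4+o(1)\to\int\phi\,d\M$ in law.

Given $\F_4$, the event $\mathcal E_x$ is independent of the family $(\mathcal E_{x'})_{|x-x'|\ge3}$. The Chen--Stein bound \cite[Theorem 1]{AGG} then states that
\[
\Bigl|\Pb[\text{no }\mathcal E_x\text{ occurs}\mid\F_4]-e^{-\sum\pi_x}\Bigr|\le\sum_{|x-x'|\le2}\pi_x\pi_{x'}+\sum_{0<|x-x'|\le2}\Pb[\mathcal E_x\cap\mathcal E_{x'}\mid\F_4].
\]
Since $\mathcal E_x\subset\{Q_x<Cy_x\}$ for a constant $C$, Lemma \ref{short} bounds the right-hand side by $o(1)\sum_\Lambda\rho(y_x)$. This proves \eqref{goal}.

It remains to control the endpoints. Let $d=\lfloor\delta n\rfloor$. By Theorem \ref{scale},
\[
\frac1{\nu_n}\max_{x\le d}e^{V_n(x)}\law\frac{Z_d}{\nu_d}\cdot\frac{\nu_d}{\nu_n}\prod_{k=d+1}^n\Theta_k^{-1}.
\]
The sequence $Z_d/\nu_d$ is tight by Corollary \ref{limit}. The second factor has mean $\nu_de_n/(\nu_ne_d)$, which tends to $\delta$ by Lemma \ref{short}. So the probability of a point in $[0,\delta]\times(h,\infty]$ tends to $0$ as $n\to\infty$ and then $\delta\to0$. The same holds near $1$, and $\M$ has no atoms.
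\end{proof}

\section{Proofs of Theorems \ref{nested} and \ref{chaos}}

\begin{proof}[Proof of Theorem \ref{nested}]
Fix $a,b,c,d$ and the $r_j$, and regard $\tau$ as a complex variable in the half-plane $\Re(\tau)<\min_j(r_{j+1}-r_j)$. On the contours, $K(z_j-z_i)$ is holomorphic in $\tau$ and has polynomial growth, locally uniformly in $\tau$, while $W$ decays exponentially. So the left-hand side of \eqref{nest} is holomorphic in this half-plane. The right-hand side is meromorphic. It is therefore enough to treat $\tau=-\theta$ with $0<\theta<1$.

In this case $K$ is holomorphic for $\Re(z)>-\theta$, so we can move the contours of $z_2,\dots,z_n$, in this order, to $\Re(z)=r_1$. After a translation, which changes neither $\Delta$ nor $\Sigma$, we may assume that $r_1=0$ and $a,b,c,d>0$. The reflection formula gives
\[
K(z)=\frac{\Gamma(\theta+z)\Gamma(\theta-z)}{\Gamma(z)\Gamma(-z)}\cdot\frac{\sin\pi(z-\theta)}{\sin\pi z}.
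\]
The identity \cite[III, (1.4)]{Mac},
\[
\sum_{\sigma\in S_n}\prod_{i<j}\frac{y_{\sigma(i)}-t\,y_{\sigma(j)}}{y_{\sigma(i)}-y_{\sigma(j)}}=\prod_{j=1}^n\frac{1-t^j}{1-t},
\]
with $y_j=e^{-2\pi\ii z_j}$ and $t=e^{2\pi\ii\theta}$, reads
\[
\sum_{\sigma\in S_n}\prod_{i<j}\frac{\sin\pi(z_{\sigma(j)}-z_{\sigma(i)}-\theta)}{\sin\pi(z_{\sigma(j)}-z_{\sigma(i)})}=\prod_{j=1}^n\frac{\sin\pi j\theta}{\sin\pi\theta}.
\]
Averaging the integrand over permutations of the variables, we conclude that the left-hand side of \eqref{nest} is $I_n\prod_{j=1}^n\sin(\pi j\theta)/\sin(\pi\theta)$. Now apply Corollary \ref{hahn} and
\[
\frac{\Gamma(j\theta)\sin\pi j\theta}{\Gamma(\theta)\sin\pi\theta}=\frac{\Gamma(1-\theta)}{\Gamma(1-j\theta)}.\qedhere
\]
\end{proof}

We turn to Theorem \ref{chaos}. From now on constants may depend on $\tau$, $\delta$ and $\phi$. Let $m_0$ be the power of $2$ in $(\delta n/8,\delta n/4]$. The \emph{scales} are the numbers $4,8,\dots,m_0$, and the letters $k,m$ denote scales.

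We begin with moments. For $j\ge4$ let $\kappa_j(q)=\log\E[\Theta_j^{-q}]-q\log\E[\Theta_j^{-1}]$, and define $\kappa_I$ in the same way from $U_I$. Then $\kappa_j(0)=\kappa_j(1)=0$ and
\begin{equation}\label{kappa}
\kappa_j''(q)=\psi'(\tau j-\tau-q)+\psi'(\tau j+1-q)=\frac2{\tau j}+O(j^{-2}).
\end{equation}
The error is uniform for $q\in[0,2]$, and also for $q$ in any compact set once $j$ is large. If $|I|=j$, then $\kappa_I=\kappa_j$ for left and right intervals, and $\kappa_I=\kappa_j-\kappa_{j+1}$ for inner intervals by \eqref{bg}. For an interval $J$ of length $d$ that meets $\Lambda$, we claim that
\begin{equation}\label{tele}
\sum_{I\supseteq J,\ |I|\ge k}\kappa_I=\sum_{j=\max(d,k)}^n\kappa_j+(k-d)_+\,\kappa_k .
\end{equation}
Indeed, assign arbitrary values to $\kappa_1,\kappa_2,\kappa_3$ and extend $\kappa_I$ to all intervals by the same rules. The sum over all $I\supseteq J$ telescopes to $\sum_{j=d}^n\kappa_j$, as in Theorem \ref{scale}. The intervals $I\supseteq J$ with $|I|<k$ are inner. They contribute $\sum_{j=d}^{k-1}(j-d+1)(\kappa_j-\kappa_{j+1})$, and subtracting this gives \eqref{tele}.

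For an interval $J$ of length $k$ that meets $\Lambda$, put
\[
w(J)=\prod_{I\supseteq J}\frac{U_I^{-1}}{\E[U_I^{-1}]},\qquad S(J)=\log w(J)-\E[w(J)\log w(J)].
\]
Let $w$ be either $w(J)$ or $w_k(x)$ with $x\in\Lambda$. By \eqref{kappa} and \eqref{tele}, the law of $w$ does not depend on the position of $J$ or $x$, and
\begin{equation}\label{mom}
\log\E[w^q]=\frac{q(q-1)}\tau\log\frac nk+O(1)\quad(0\le q\le2),\qquad\E[w\log w]=\frac1\tau\log\frac nk+O(1).
\end{equation}
This already gives the last assertion of Theorem \ref{chaos}. For the other two we need the following lemmas.

\begin{lemma}[Large scales]\label{coarse}
If $m/n\to\varepsilon>0$ along a sequence of $n$, then $D_m\to\int\phi\,d\M_\varepsilon$ in law along that sequence.
\end{lemma}

\begin{proof}
For bounded $q$ and long intervals, $\kappa_I'''(q)$ is $O(|I|^{-3})$ if $I$ is inner and $O(|I|^{-2})$ otherwise. The same bounds therefore hold for $\kappa_I(q)-\frac12q(q-1)\kappa_I''(0)$, and these errors sum to $O(1/n)$ over $|I|\ge m$. Hence, for $x_1,\dots,x_r\in\Lambda$ and fixed real $q_1,\dots,q_r$,
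\[
\log\E\prod_iw_m(x_i)^{q_i}=\frac12\sum_{i,j}q_iq_jC_n(x_i,x_j)-\frac12\sum_iq_iC_n(x_i,x_i)+O(1/n),
\]
where $C_n(x,y)$ is the sum of $\kappa_I''(0)$ over the intervals $I\ni x,y$ with $|I|\ge m$. By \eqref{kappa} and \eqref{tele}, $C_n(x,y)$ differs by $o(1)$, uniformly, from \eqref{cov} at $(x/n,y/n)$.

Thus, whenever $x_i/n\to t_i$, the vector $(\log w_m(x_i))_i$ converges in law to $(\omega_\varepsilon(t_i)-\sigma_\varepsilon^2/2)_i$, with all exponential moments. It follows that $(\mu_m(x_i))_i$ is uniformly integrable and converges in law to the density of $\M_\varepsilon$ at the points $t_i$. By compactness and the continuity of \eqref{cov},
\[
\lim_{\eta\to0}\limsup_n\max_{x,y\in\Lambda,\ |x-y|\le\eta n}\E|\mu_m(x)-\mu_m(y)|=0 .
\]
So $D_m$ is approximated in $L^1$, uniformly in large $n$, by Riemann sums with a fixed number of terms. These converge in law to the Riemann sums of $\int\phi\,d\M_\varepsilon$.
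\end{proof}

\begin{lemma}[Small scales]\label{fine}
For each $x\in\Lambda$ let $\Phi(x)$ be a function of the weights $U_I$ with $I\ni x$ and $|I|\ge4$. Put $\Phi_k(x)=\E[\Phi(x)\mid\F_k]$. For $1<p\le2$,
\[
\E\Bigl|\frac1n\sum_{x\in\Lambda}\phi(x/n)\bigl(\Phi_4(x)-\Phi_m(x)\bigr)\Bigr|^p\le C\sum_{k<m}\Bigl(\frac kn\Bigr)^{p-1}\max_{x\in\Lambda}\E|\Phi_k(x)|^p .
\]
\end{lemma}

\begin{proof}
Martingale differences $d_i$ satisfy $\E|\sum d_i|^p\le2\sum\E|d_i|^p$ by \cite{vBE}. Apply this first to the terms $\frac1n\sum_x\phi(x/n)(\Phi_k(x)-\Phi_{2k}(x))$, $k<m$. Then split each term into $O(n/k)$ sums over blocks of $2k$ consecutive sites. An interval of length less than $2k$ cannot meet two non-adjacent blocks. So, given $\F_{2k}$, the sums over even blocks are independent and centered, and so are those over odd blocks. Each has $p$th moment at most $C(k/n)^p\max_x\E|\Phi_k(x)|^p$. A second application of the inequality completes the proof.
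\end{proof}

\begin{lemma}[Killed walks]\label{walk}
Let $\xi_0,\dots,\xi_N$ be independent and centered, with log-concave densities, ${\rm Var}(\xi_i)\ge1$ and $\E[e^{\xi_i/2}]\le C_0$. Let $R_i=\xi_0+\dots+\xi_i$, $A\ge0$ and $T=\min\{i:R_i>A\}$, with $\min\emptyset=\infty$. There is $C=C(C_0)$ such that for $0\le l\le N$,
\begin{gather}
0\le\E\bigl[(A-R_N)1_{T>N}\mid\xi_0,\dots,\xi_l\bigr]-(A-R_l)1_{T>l}\le C\,1_{T>l},\label{w1}\\
\sum_{i=l}^N\E\bigl[e^{(R_i-A)/2};\,T>i\bigr]\le C\,\Pb[T>l],\label{w2}\\
\Pb[T>l]\le C(1+A)(l+1)^{-1/4}.\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
We use the following standard facts, see \cite[Section 5]{LV}. A centered variable $\xi$ with a log-concave density has a log-concave survival function, satisfies $\Pb[\xi>0]\ge1/e$, and has density at most ${\rm Var}(\xi)^{-1/2}$. Log-concavity is preserved by independent sums. In particular, for $a\ge0$,
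\begin{equation}\label{over}
\E[e^{(\xi_i-a)/2}\mid\xi_i>a]\le\E[e^{\xi_i/2}\mid\xi_i>0]\le eC_0 .
\end{equation}

By optional stopping, the difference in \eqref{w1} is the conditional mean of $(R_T-A)1_{l<T\le N}$. So \eqref{w1} follows from \eqref{over}. In the same way, $\E[A-R_l;\,T>l]\le A+C$. The density of $R_l$ is at most $(l+1)^{-1/2}$, so for $y>0$,
\[
\Pb[T>l]\le(A+C)/y+y(l+1)^{-1/2}.
\]
Taking $y=(l+1)^{1/4}$ gives \eqref{w3}.

Since $\Pb[|\xi_i|>1/4]\ge1/2$, there is an absolute constant $c>0$ with $\E[e^{\xi_i/2}]\ge1+c$. Let $a_i$ be the $i$th term in \eqref{w2}. By \eqref{over}, $(1+c)a_i\le a_{i+1}+eC_0\Pb[T=i+1]$. Sum over $l\le i<N$ and use $a_N\le\Pb[T>l]$ to get \eqref{w2}.
\end{proof}

At $\tau=1$ we apply Lemma \ref{walk} to two walks, whose $i$th step corresponds to the scale $2^{-i}m_0$. The first is $S_{m_0}(x),S_{m_0/2}(x),\dots,S_4(x)$ under the measure $\Pb_x=w_4(x)\Pb$. For the second, call $\{lk,\dots,(l+1)k-1\}$ a \emph{block} if $k$ is a scale and the set meets $\Lambda$. The walk consists of the values $S(J')$ on the blocks $J'$ containing a given block $J$, under the measure $w(J)\Pb$. The law of each step is independent of $x$ and $J$.

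We check the hypotheses. Under either measure the weights remain independent. Each $-\log U_I$ is a sum of two exponential variables or of two variables of the form $-\log G_a$. Its density is thus log-concave, and remains so after exponential tilting. Each step has the form $\xi=\log v-\E[v\log v]$, where $v$ is the first value of $w$ or a ratio of two consecutive values. Under the tilted measure $\xi$ is centered, and the mean of $e^{\xi/2}$ is at most $\E[v^{3/2}]\le C$, by \eqref{mom} and $\E[v\log v]\ge0$. Finally, $\kappa_j''(1)\ge2/j$, and an inner interval of length $j$ has $\kappa_I''(1)=(j-2)^{-2}+j^{-2}\ge2/j^2$. For both walks, the step at scale $k$ therefore has variance at least $\sum_{j=k}^{2k-1}2/j>1$.

\begin{lemma}[Barrier]\label{barrier}
Let $\tau=1$ and $A\ge0$. Let $\mathcal B$ be the event that $S_k(x)\le A$ for all scales $k$ and all $x\in\Lambda$. Then $\Pb[\mathcal B^c]\le Ce^{-A}$.
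\end{lemma}

\begin{proof}
Let $J$ be a block of length $k$ and let $x\in J\cap\Lambda$. An interval $I\ni x$ with $|I|\ge k$ that does not contain $J$ contains exactly one endpoint of $J$. Sorting by this endpoint, we write
\[
w_k(x)=w(J)\,v^-(x)\,v^+(x).
\]
The processes $v^-$ and $v^+$ are independent of each other and of the weights of the intervals containing $J$. They are mean one martingales in $x$, one in each direction. By \eqref{mom} their moments of order $3/2$ are bounded. By Doob's inequality, $v_J=\max_{x\in J\cap\Lambda}v^-(x)v^+(x)$ satisfies $\E[v_J^{3/2}]\le C$. Also by \eqref{mom},
\[
e^{S_k(x)}\le Ce^{S(J)}v_J,\qquad e^{S(J)}\le C\,\frac kn\,w(J).
\]

Call $J$ \emph{alive} if $S(J')\le A$ for all blocks $J'\supseteq J$. Call $J$ \emph{first} if this inequality fails for $J$ but holds for all larger blocks containing $J$. On $\mathcal B^c$, either some block is first, or some alive block has $Ce^{S(J)}v_J>e^A$. Hence
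\[
\Pb[\mathcal B^c]\le\sum_J\Bigl(\E\bigl[e^{S(J)-A};\,J\text{ first}\bigr]+C\,\E\bigl[e^{3(S(J)-A)/2};\,J\text{ alive}\bigr]\Bigr).
\]
There are at most $2n/k$ blocks of length $k$. Passing to the measures $w(J)\Pb$, we bound the sum, in the notation of Lemma \ref{walk} for the second walk, by
\[
Ce^{-A}\sum_i\Bigl(\Pb[T=i]+\E\bigl[e^{(R_i-A)/2};\,T>i\bigr]\Bigr).
\]
By \eqref{w2} this is at most $Ce^{-A}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chaos}]
Passing to subsequences, we may assume that $m_0/n\to\varepsilon_0>0$. Let $m=2^{-l}m_0$. By Lemma \ref{coarse} and Theorem \ref{exist}, $D_m\to\int\phi\,d\M$ in law as $n\to\infty$ and then $l\to\infty$. We must show that $D_4-D_m\to0$ in probability in the same order of limits, and that $\max_\Lambda w_4/n\to0$.

Let $\tau>1$. Choose $1<p<\min(\tau,2)$ and put $\gamma=(p-1)(1-p/\tau)>0$. Lemma \ref{fine} with $\Phi=w_4$, together with \eqref{mom}, gives
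\[
\E|D_4-D_m|^p\le C(m/n)^\gamma,\qquad\sum_{x\in\Lambda}\E\bigl[(w_4(x)/n)^p\bigr]\le Cn^{-\gamma}.
\]
This settles the subcritical case.

Let $\tau=1$. Let $\mathcal A_k(x)$ be the event that $S_{k'}(x)\le A$ for all scales $k'\ge k$, and take
\[
\Phi(x)=(A-S_4(x))\,w_4(x)\,1_{\mathcal A_4(x)}.
\]
By \eqref{w1} for the first walk,
\begin{equation}\label{Phik}
\Phi_k(x)=\bigl(A-S_k(x)+O(1)\bigr)\,w_k(x)\,1_{\mathcal A_k(x)}.
\end{equation}
Since $(k/n)w_k(x)\le Ce^{S_k(x)}$ by \eqref{mom}, we have
\[
\frac kn\,\E[\Phi_k(x)^2]\le C\,\E_x\bigl[e^{S_k(x)}(A-S_k(x)+C)^2;\,\mathcal A_k(x)\bigr]\le Ce^A\,\E_x\bigl[e^{(S_k(x)-A)/2};\,\mathcal A_k(x)\bigr].
\]
Write $p_l=\Pb_x[\mathcal A_m(x)]$, so that $p_l\le C(1+A)(l+1)^{-1/4}$ by \eqref{w3}. Lemma \ref{fine} with $p=2$ and \eqref{w2} give
\[
\E\Bigl|\frac1n\sum_x\phi(x/n)\bigl(\Phi_4(x)-\Phi_m(x)\bigr)\Bigr|^2\le Ce^Ap_l .
\]
On the other hand, \eqref{Phik} gives $\E\bigl[|\Phi_k(x)-\mu_k(x)|;\,\mathcal B\bigr]\le(A+C)p_l$ for $k=4$ and for $k=m$. Combining these bounds with Lemma \ref{barrier}, we obtain for every $\eta>0$
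\[
\Pb\bigl[|D_4-D_m|>\eta\bigr]\le Ce^{-A}+C\bigl(e^A\eta^{-2}+(1+A)\eta^{-1}\bigr)p_l .
\]
Let $n\to\infty$, then $l\to\infty$, and then $A\to\infty$. Finally,
\[
\E\Bigl[\max_{x\in\Lambda}\frac{w_4(x)}n;\,\mathcal B\Bigr]\le\frac1n\sum_{x\in\Lambda}\Pb_x[\mathcal A_4(x)],
\]
which tends to $0$ as $n\to\infty$ by \eqref{w3}. Since $\Pb[\mathcal B^c]\le Ce^{-A}$ and $A$ is arbitrary, the proof is complete.
\end{proof}

\section{Conclusions}

We constructed a lattice log-correlated field whose maximum has an explicit law at every size. It is solvable because the laws of all its weights come from a single kernel, which continues Gustafson's Mellin--Barnes kernel to negative coupling. In the homogeneous case the field is stationary and exactly scale invariant. Its single-site weight is a probability distribution precisely up to the critical point of multiplicative chaos.

The exact law accounts for the structure of the Selberg integral distribution found in \cite{O14}. The infinite product for its Mellin transform gains one group of factors with each lattice site, and its Barnes beta, Fr\'echet and lognormal components are limits of exact finite-size factors. The scaling limit of the extremal process ties these formulas to the limit lognormal measure and to the derivative martingale.

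Two questions remain open. Our proof of Theorem \ref{factor} is analytic, and it would be valuable to find a transformation of the weights that produces the independent factors pathwise. We also do not know whether there is an equally simple field on the discrete circle, which would give a finite-size maximum with the Fyodorov--Bouchaud limit.

\end{document}
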